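\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{algo}[definition]{Algorithm}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ind}[1]{\mathbf{1}\!\left[#1\right]}

\title{\bf Approximate Pattern Matching Below the $1/\sqrt{\eps}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of $(1\pm\eps)$-approximating the $\ell_p$ distance between a pattern of length $m$ and every window of a text of length $n$. Studen\'y and Uzna\'nski solved it in time $\tO(n/\eps)$ for every constant $p\ge0$. For Hamming distance ($p=0$) the exponent of $1/\eps$ has since been lowered to about $2/3$, and combinatorial algorithms are not expected to go below $1/2$.

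We give a randomized algorithm running in time $\tO(n/\eps^{\gamma}+\poly(1/\eps))$ with an explicit exponent $\gamma<1/(p+2)$, for every constant $p\ge 0$ and every pattern length. One can take $\gamma=0.473$ for Hamming distance and $\gamma=0.269$ for $\ell_1$ distance. The main tool is a deterministic algorithm that multiplies many sparse vectors by one arbitrary matrix almost as if the matrix were a Kronecker product.
\end{abstract}

\section{Introduction}
In the text-to-pattern distance problem we slide a pattern $P$ of length $m$ along a text $T$ of length $n$ and report their distance at every alignment. Over an alphabet of size $\sigma$, any distance that is a sum of per-letter costs can be computed with one convolution per letter, in time $\tO(n\sigma)$ \cite{FP74,LP11}. For Hamming distance, treating rare letters separately gives $\tO(n\sqrt m)$ \cite{Abr87,Kos87}. This bound stood until Fischer, Jin, Polak and Uzna\'nski \cite{FJPU26} improved it to $\bigo(nm^{1/2-\eta})$ for a small constant $\eta>0$.

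If a relative error $\eps$ is allowed, the time per letter depends essentially only on $\eps$, and the central question is how. For Hamming distance, Karloff \cite{Kar93} obtained $\tO(n/\eps^2)$, and Kopelowitz and Porat \cite{KP15,KP18} obtained $\tO(n/\eps)$. The latter bound was extended to $\ell_1$ by Gawrychowski and Uzna\'nski \cite{GU18}, and to $\ell_p$ for every constant $p$ by Studen\'y and Uzna\'nski \cite{SU19}. We know of no better published bound for $p>0$, except for even integers $p$, where the exact problem takes near-linear time.

For Hamming distance there has been further progress. Chan et al.\ \cite{CGKKP20} achieved near-linear time for $m\ge\eps^{-28}$. For general $m$, Chan, Jin, Vassilevska Williams and Xu \cite{CJVX23} reached $\tO(n/\eps^{0.93})$, and Fischer, Kirkpatrick and Nakos \cite{FKN26} reached $\tO(n/\eps^{2/3})$. Uzna\'nski \cite{Uzn26} then gave an algorithm running in time $\tO(n+\eps^{-2}n/m)$. Taking the better of \cite{Uzn26} and \cite{FJPU26} brings the exponent slightly below $2/3$. On the other side, an exponent below $1/2$ is impossible for combinatorial algorithms under the combinatorial Boolean matrix multiplication conjecture, even when $n$ is an arbitrarily large polynomial in $1/\eps$. This follows from \cite{GU18}; see Section~\ref{sec:hamming}.

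After \cite{Uzn26}, the dependence on $\eps$ comes entirely from short patterns, with $m<\eps^{-2}$. The bounds above are obtained by cutting the text into pieces of length $\bigo(m)$ and solving each piece separately. But all these pieces are compared with the same pattern. We show that they can share much of the work. This lowers the exponent below $1/2$ for Hamming distance, and below $1/(p+2)$ for $\ell_p$ distance.

\subsection{Definitions and preliminaries.}
\paragraph{Model.}
We write $[k]=\{0,\ldots,k-1\}$ and index strings from zero. The input is $T\in[U]^n$ and $P\in[U]^m$, where $m\le n$ and $U\le n^{\bigo(1)}$. We use a word RAM with $\Theta(\log n)$-bit words. The parameters $p\ge0$ and $\delta\in(0,1)$ are constants, and $\tO$ hides factors polylogarithmic in $n$, which may depend on them. \emph{With high probability} means with probability $1-n^{-k}$ for any desired constant $k$. We assume $m\ge2$ and $1/n\le\eps\le1/2$. For smaller $\eps$ the naive algorithm already takes time $\poly(1/\eps)$.

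\paragraph{Text-to-pattern distance.}
For a cost function $d$ on pairs of letters, the text-to-pattern distance is the array
$$S[t]=\sum_{j\in[m]}d(T_{t+j},P_j),\qquad 0\le t\le n-m .$$
Except in Theorem~\ref{th:exact}, we take $d(x,y)=|x-y|^p$ with $0^0=0$. Then $S[t]$ is the Hamming distance if $p=0$, and $S[t]^{1/p}$ is the $\ell_p$ distance if $p>0$. As $p$ is constant, it suffices to approximate $S$ within a factor $1\pm\bigo(\eps)$. Since $|x_0-x_k|\le k\max_l|x_{l-1}-x_l|$, we have
\begin{equation}\label{eq:triangle}
d(x_0,x_k)\le k^p\sum_{l=1}^k d(x_{l-1},x_l).
\end{equation}

\paragraph{Rounding and arithmetic operations.}
All real and complex numbers that we use have magnitude $n^{\bigo(1)}$, and we keep $\Theta(\log^2n)$ fractional bits. Each output is a polynomially long sum of products of $\bigo(\log n)$ such numbers, only $\bigo(1)$ of which exceed $1$ in magnitude. The total rounding error is therefore $n^{-\omega(1)}$. Every nonzero $S[t]$ is at least $1$, so we ignore this error.

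\subsection{Our results.}
Let $\theta=(3-\sqrt5)/2$, so that $(1-\theta)^2=\theta$, and define
\begin{equation}\label{eq:gamma}
\gamma_p=\max_{0<c\le\theta}\ \frac{2}{1+2/\sqrt c+2p/(1-c)} .
\end{equation}

\begin{theorem}\label{th:main}
For all constants $p\ge0$ and $\delta>0$ there are a constant $C$ and a randomized algorithm that computes a $(1\pm\eps)$-approximation of all text-to-pattern $\ell_p$ distances in time
$$\tO\big(n/\eps^{\gamma_p+\delta}+1/\eps^{C}\big).$$
All the estimates are correct with high probability.
\end{theorem}

The denominator in \eqref{eq:gamma} is at least $2+\sqrt5+2p$, so $\gamma_p<1/(p+2)$. In particular,
$$\gamma_0=2\sqrt5-4<0.473,\qquad \gamma_{1/2}<0.342,\qquad \gamma_1<0.269,\qquad \gamma_3<0.155 .$$

The algorithms of \cite{SU19} reduce the problem to exact instances over a small alphabet, and then pay one convolution per letter. Our starting point is that this last step can be improved on a long text.

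\begin{theorem}\label{th:exact}
For every $\delta>0$ there is a constant $C$ such that the following holds. Let $d$ be any table of integer costs of magnitude $n^{\bigo(1)}$ over an alphabet of size $\sigma=m^{\ell}\le n^{\bigo(1)}$. Then the text-to-pattern distance under $d$ can be computed exactly and deterministically in time
$$\tO\big(n\cdot m^{\ell/(1+\ell)}\cdot(m\sigma)^\delta+(m\sigma)^C\big).$$
\end{theorem}

The additive terms are a real limitation. Our proof gives $C=2^{\bigo(1/\delta)}$, and the first term in Theorem~\ref{th:main} dominates when $\eps\ge n^{-1/C}$. We do not improve the known bounds when $n=\Theta(m)$ and $\eps<m^{-1/2}$.

\paragraph{Relation to earlier techniques.}
Both theorems rest on Theorem~\ref{th:sparse}, which is the transpose of a statement about selected entries of a matrix product. Polynomial savings for selected entries were discovered by Alman and Vassilevska Williams \cite{AV26}; see also \cite{KL26,MMDS26}. We let one dimension be a very large polynomial in the other two, and obtain an explicit trade-off by a different construction. It combines local decoding of Reed--Muller codes \cite{BF90}, the inclusion--exclusion over a cube familiar from private information retrieval \cite{CGKS98}, and Yates's algorithm \cite{Yat37}, pruned to the requested outputs as in \cite{AV26}. Its use of the instance number as scratch space is in the spirit of catalytic computation \cite{CM24}.

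The reduction from approximate distances borrows two ideas from Uzna\'nski \cite{Uzn26}. One is a Fourier estimator with random shifts and phases. The other is the marking of exceptional positions by means of an almost invariant set of offsets. We modify both so that the pattern side is the same for all pieces of the text, and we extend the marking from equality to numerical distances.

\section{Exact computation on long texts}\label{sec:exact}
A piece of the text can be written as a sparse vector with one coordinate for each pair (position, letter). Its contribution to $S$ is the product of this vector with a matrix that does not depend on the piece. We therefore consider the following problem.

\begin{theorem}\label{th:sparse}
For every $\delta>0$ there is a constant $C$ such that the following holds. Let $B$ be an $M\times D$ matrix with $D\le M$, and suppose we are given $N$ vectors $z$ of length $M$, each with at most $Q$ nonzero entries. Assume that $M,N\le n^{\bigo(1)}$ and that all entries are integers with $\tO(1)$ bits. Then for any $x\in[0,1]$, all products $z^{\mathsf T}B$ can be computed deterministically in time
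$$\tO\big(N\cdot M^\delta D^x(Q+M^{1-x})+M^C\big).$$
\end{theorem}

By scaling, and by separating real and imaginary parts, the theorem also applies to complex entries at our working precision.

If $B$ were a Kronecker product of many small matrices of equal shape, the bound would be easy. Applying an $x$ fraction of the factors to $z$ creates at most $QD^x$ nonzero entries. The resulting vector has length $D^xM^{1-x}$, and the other factors can be applied to it as to a dense vector. In three steps we obtain the same behaviour from an arbitrary matrix.

\paragraph{Parameters.}
Fix the constants $r=\lceil12^{2/\delta}\rceil$, $u=r^2$ and $k=\lceil4u/\delta\rceil$. Let $a$ be the least positive multiple of $k$ with $r^a\ge M$, and let $s=\lceil D^{1/a}\rceil$. Then
$$r^a=\bigo(M),\qquad s\le r,\qquad s^a\le2^aD .$$
Pad $B$ with zeros, and index its rows by $i\in[r]^a$ and its columns by $j\in[s]^a$. We call the digit positions $1,\ldots,a$ \emph{levels}. Put $Z=u^{ua/k}=(r^a)^{2u/k}$. The constants were chosen so that
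\begin{equation}\label{eq:overhead}
Z\cdot12^a=\bigo(M^\delta).
\end{equation}

We compute the products modulo $\tO(1)$ primes $q\in[Z/2,Z]$ and use Chinese remaindering. There are enough such primes unless $Z=\tO(1)$. In that case also $M=\tO(1)$, and the naive algorithm suffices. From now on fix one prime $q$.

Let $\Gamma=[\lfloor q/k\rfloor]^k\subseteq\F_q^k$, so $|\Gamma|=\Theta(Z^k)$. We process the vectors in batches of size $|\Gamma|$, and name the vectors of a batch $z_t$ for $t\in\Gamma$. Let $W$ be the set of pairs $(t,i)$ with $z_t(i)\ne0$. We construct a linear circuit over $\F_q$ that takes inputs $X_j(t)$, for $t\in\Gamma$ and $j\in[s]^a$, and outputs
\begin{equation}\label{eq:selected}
\sum_jB_{ij}X_j(t)\qquad\text{for all }(t,i)\in W .
\end{equation}
Reversing all wires of a linear circuit transposes the map it computes. The transpose of \eqref{eq:selected} takes the values $z_t(i)$ to the products $z_t^{\mathsf T}B$. So it is enough to construct this circuit within the claimed time.

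\paragraph{First step: reading the input elsewhere.}
Consider integer vectors $w$ with $ua$ coordinates $w_{l,g,g'}$, where $l$ is a level and $g,g'\in[r]$. Let $\Omega=[u]^{ua}$ and $\Omega^+=[u+1]^{ua}$. Then
$$|\Omega|=Z^k,\qquad |\Omega^+|=(1+1/u)^{ua}\,|\Omega|=\bigo(3^a|\Gamma|).$$
Split the coordinates into $k$ equal groups, read each group as a numeral in base $u$, and reduce it modulo $q$. This defines an additive map $\pi:\Z^{ua}\to\F_q^k$. Since $q\le Z$, it maps $\Omega$ onto $\F_q^k$, and a preimage is found by writing out digits.

For a set $J$ of levels, let $v_J(i,j)$ be the vector with ones at the coordinates $(l,i_l,j_l)$, $l\in J$, and zeros elsewhere. Write $v(i,j)$ when $J$ contains all levels.

Extend each $X_j$ to a polynomial on $\F_q^k$ of degree less than $\lfloor q/k\rfloor$ in each variable. For $\lambda\in\F_q\setminus\{0\}$ and $w\in\Omega^+$ define $Y^\lambda_j(w)=X_j(\lambda\pi(w))$. For each $t\in\Gamma$ choose $w^{\lambda,t}\in\Omega$ with $\lambda\pi(w^{\lambda,t})=t$.

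\begin{lemma}\label{lem:decode}
For all $t\in\Gamma$ and all $i,j$ we have $X_j(t)=-\sum_{\lambda\ne0}Y_j^\lambda\big(w^{\lambda,t}+v(i,j)\big)$.
\end{lemma}
\begin{proof}
The summand equals $f(\lambda)$, where $f(\lambda)=X_j\big(t+\lambda\pi(v(i,j))\big)$. This is a polynomial of degree at most $q-k\le q-2$. The values of such a polynomial on $\F_q$ sum to zero, and $f(0)=X_j(t)$.
\end{proof}

At the price of a factor $q$, we may thus fix $\lambda$, write $Y=Y^\lambda$, and compute
\begin{equation}\label{eq:shifted}
A(w,i)=\sum_jB_{ij}\,Y_j\big(w+v(i,j)\big)
\end{equation}
at $|W|$ given pairs $(w,i)$ with $w\in\Omega$. The point is that the displacement $v(i,j)$ now identifies the matrix entry.

\paragraph{Second step: removing the matrix.}
Tabulate on $\Omega^+$ the function
$$\Phi(w)=\sum_{i,j}B_{ij}\prod_{l=1}^aw_{l,i_l,j_l}\pmod q .$$
This takes time $\tO(\poly(M))$ and is done once for all batches.

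\begin{lemma}\label{lem:cube}
We have $A=\sum_J(-1)^{a-|J|}A_J$, where $J$ ranges over all sets of levels and
$$A_J(w,i)=\sum_j\Phi\big(w+v_J(i,j)\big)\,Y_j\big(w+v(i,j)\big).$$
\end{lemma}
\begin{proof}
The function $\Phi$ is linear in the coordinates of each level. Taking its finite difference in the coordinate $(l,i_l,j_l)$, once for every $l$, therefore leaves the coefficient $B_{ij}$. In other words, $\sum_J(-1)^{a-|J|}\Phi(w+v_J(i,j))=B_{ij}$ for every $w$. Substitute this into \eqref{eq:shifted}.
\end{proof}

\paragraph{Third step: one level at a time.}
\begin{lemma}\label{lem:yates}
For every $J$, the $|W|$ requested values of $A_J$ are computed from $Y$ by a linear circuit that can be constructed in time $\tO\big(6^a|\Gamma|\,D^x(Q+M^{1-x})\big)$.
\end{lemma}
\begin{proof}
Renumber the levels so that $J=\{1,\ldots,b\}$. We define arrays $F_a,\ldots,F_0$. The array $F_l$ is indexed by $(w;j_1,\ldots,j_l;i_{l+1},\ldots,i_a)$, where the coordinates of $w$ lie in $[u+1]$ on the first $l$ levels and in $[u]$ on the others. Start with $F_a(w;j)=Y_j(w)$ and put
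$$F_{l-1}(w;j_{<l};i_{\ge l})=\sum_{j_l\in[s]}F_l\big(w+v_{\{l\}}(i,j);\,j_{\le l};\,i_{>l}\big).$$
This is well defined because $v_{\{l\}}(i,j)$ depends only on $i_l$ and $j_l$. There is one additional operation: as soon as $F_b$ is formed, each of its entries is multiplied by $\Phi(w)$, where $w$ is the first index of that entry. When we unfold $F_0(w;i)$, this multiplication takes place at the point $w+v_J(i,j)$. Hence $F_0=A_J$.

Let $l_0=\lceil xa\rceil$. Compute $F_a,\ldots,F_{l_0}$ in full. As $s\le r$, each of these arrays has at most $|\Omega^+|s^{l_0}r^{a-l_0}$ entries, and each entry takes $\bigo(1)$ operations. Then obtain every requested entry of $F_0$ by unfolding the recurrence as far as $F_{l_0}$, in $\bigo(as^{l_0})$ operations. The bound follows from $s^{l_0}=\bigo(2^aD^x)$, $r^{a-l_0}=\bigo(M^{1-x})$, $|\Omega^+|=\bigo(3^a|\Gamma|)$ and $|W|\le Q|\Gamma|$.
\end{proof}

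\begin{proof}[Proof of Theorem~\ref{th:sparse}]
Extending all the $X_j$ to $\F_q^k$, one variable at a time, takes $\tO(q\cdot q^ks^a)=\tO(Z2^a|\Gamma|D)$ operations, and $D\le D^xM^{1-x}$. We then use Lemma~\ref{lem:yates} for fewer than $Z2^a$ pairs $(\lambda,J)$, and combine the results by Lemmas~\ref{lem:decode} and~\ref{lem:cube}. By \eqref{eq:overhead}, a batch takes time $\tO(|\Gamma|M^\delta D^x(Q+M^{1-x}))$. Since $|\Gamma|=\bigo(M^{2u})$, the tables of $\Phi$ and the padding of the last batch cost $\tO(M^{2u+\bigo(1)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
Assume $\sigma\ge2$, and cut the text into pieces of length $m$ (the last may be shorter). Encode a piece by the indicator vector of its pairs (position $i$, letter $y$). It contributes to the $2m-1$ alignments at offsets $-m<e<m$ from its start, through the matrix $B_{(i,y),e}=d(y,P_{i-e})$, where the entry is zero if $i-e\notin[m]$. Apply Theorem~\ref{th:sparse} with $M=m^{1+\ell}$, $D=2m-1$, $Q=m$ and $x=\ell/(1+\ell)$, so that $M^{1-x}=m$.
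\end{proof}

\section{Approximation of \texorpdfstring{$\ell_p$}{lp} distances}
In this section we prove Theorem~\ref{th:main}. We first write $|x-y|^p$ as a short sum of weighted equality tests. Each test will then be split into parts with few colors, which we compute exactly, and a part with few positions, which we estimate.

\paragraph{Decomposition.}
We use the dyadic splitting of the fast multipole method \cite{GR87}.

\begin{lemma}\label{lem:kernel}
There is a function $\widetilde d$ with $|\widetilde d-d|\le\eps d$ on $[U]^2$ that is a sum of $\tau=\tO(1)$ terms of the form
\begin{equation}\label{eq:term}
A\cdot f(x)\,g(y)\cdot\ind{\lfloor x/r\rfloor=\lfloor y/r\rfloor+e}.
\end{equation}
In each term $r\le U$ is a power of two, $|e|\le3$, and $|A|\le A_0r^p$ for a constant $A_0$. The functions $f,g$ take values in $[-1,1]$ and can be evaluated in time $\tO(1)$.
\end{lemma}
\begin{proof}
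Two terms with $r=1$ and $e=\pm1$ account for the pairs with $|x-y|=1$. For a power of two $r$, let $e_r=\lfloor x/r\rfloor-\lfloor y/r\rfloor$. Then $|e_r-2e_{2r}|\le1$, so $|e_r|\le1$ implies $|e_{2r}|\le1$. Also $e_r=0$ for $r\ge U$. Hence, if $|x-y|\ge2$, exactly one $r$ satisfies $|e_r|\ge2$ and $|e_{2r}|\le1$, and for this $r$ we have $|e_r|\le3$. If $|x-y|\le1$, there is no such $r$.

Fix $r$ and $e\in\{\pm2,\pm3\}$. Given $e_r=e$, the condition $|e_{2r}|\le1$ depends only on $y$, so we include its indicator in $g$. With $x'=(x\bmod r)/r$ and $y'=(y\bmod r)/r$,
$$|x-y|^p=(r|e|)^p\sum_{k\ge0}\binom pk\Big(\frac{x'-y'}{e}\Big)^k .$$
Here $|x'-y'|/|e|\le1/2$, the coefficients $\binom pk$ are bounded, and the sum is at least $2^{-p}$. Keeping $\log_2(1/\eps)+\bigo(1)$ summands gives relative error at most $\eps$. Expand them into monomials in $x'$ and $y'$. Each monomial has coefficient $\bigo(r^p)$, because $\binom kl\le|e|^k$.
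\end{proof}

\subsection{Colored correlations}
A \emph{list} assigns a color and a weight in $[-1,1]$ to some positions of $[m]$. Its \emph{size} is the number of these positions. For a list $z$ and a color $a$, let $z_a$ be the vector of weights of color $a$, with zeros elsewhere. The \emph{correlation} of a text list $z$ and a pattern list $b$ is the array
$$\mathrm{Cor}[s]=\sum_a\sum_jz_a(j+s)\,b_a(j),\qquad s\in[m].$$
Text positions whose color does not occur in $b$ can be discarded. For long patterns we will use the following result.

\begin{theorem}[{\cite[Theorem 3.1]{Uzn26}}]\label{th:uznanski}
Let $n^{-\bigo(1)}\le\Delta\le n^{\bigo(1)}$. All entries of the correlation of two lists of size at most $h$ can be estimated with additive error $\Delta$, with high probability, in expected time $\tO(m+h^2/\Delta^2)$.
\end{theorem}

The time bound can be made worst-case by cutting off slow runs and restarting $\bigo(\log n)$ times.

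For short patterns we correlate many text lists with the \emph{same} pattern list. We say that such a task has \emph{cost} $\kappa$ if, for every constant $\delta>0$, any $N\le n^{\bigo(1)}$ text lists can be handled in total time $\tO(Nm^{1+\delta}\kappa+m^C)$, where $C$ depends only on $\delta$.

\begin{lemma}\label{lem:few}
Let $0<c\le\theta$. If the pattern list has $\bigo(m^{c/(1-c)})$ colors, correlations can be computed exactly at cost $m^c$. For an arbitrary pattern list they can be computed exactly at cost $m^\theta$.
\end{lemma}
\begin{proof}
For the first claim, use Theorem~\ref{th:sparse} with $B_{(i,a),s}=b_a(i-s)$. Here $D=Q=m$ and we may take $M=\bigo(m^{1/(1-c)})$, so the choice $x=c$ gives $M^{1-x}=\bigo(m)$.

For the second claim, split the colors as in \cite{Abr87,Kos87}. For colors with at most $m^\theta$ pattern positions, enumerate all pairs of equal color. There are at most $m^{1-\theta}=m^{\theta/(1-\theta)}$ other colors, and the first claim applies to them.
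\end{proof}

The next lemma hashes colors into classes, as in \cite{KP18}, and uses random shifts, random phases and frequency bands, as in \cite[Section 4]{Uzn26}. The bands and the numbers of classes do not depend on the text list. Each band can then be handled by one fixed matrix.

\begin{lemma}\label{lem:estimate}
Let $0<c\le\theta$ and $\Delta\ge n^{-\bigo(1)}$. Suppose that all lists have size at most $h$, where $h^2/\Delta^2=\tO(m^{c+2\sqrt c})$. Then all entries of all correlations can be estimated with additive error $\Delta$, with high probability, at cost $m^c$.
\end{lemma}
\begin{proof}
Let $G$ be the power of two in $[2m,4m)$, let $\zeta$ be a primitive $G$-th root of unity, and write $\widehat z(\xi)=\sum_iz(i)\zeta^{i\xi}$ for $\xi\in\Z_G$. Since $G\ge2m$, nothing wraps around, and
\begin{equation}\label{eq:fourier}
\mathrm{Cor}[s]=\frac1G\sum_\xi\zeta^{-s\xi}\sum_a\widehat z_a(\xi)\overline{\widehat b_a(\xi)} .
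\end{equation}
Put $E_z(\xi)=\sum_a|\widehat z_a(\xi)|^2$, and define $E_b$ in the same way. By Parseval's identity each of them sums to at most $Gh$. Sort the frequencies by decreasing $E_b$. For each power of two $D\le G$, let the band $\mathcal B_D$ consist of those with rank in $[D,2D)$. Then
$$|\mathcal B_D|\le D\qquad\text{and}\qquad E_b(\xi)\le Gh/D\quad\text{for }\xi\in\mathcal B_D .$$

\emph{The estimator.} Fix a band and let $K=\lceil10(1+\log_2G)h^2/(D\Delta^2)\rceil$. For each color $a$ of the pattern choose, uniformly and independently, a class $k_a\in[K]$, a shift $t_a\in\Z_G$ and a fourth root of unity $\chi_a$. These choices are common to all text lists. For $k\in[K]$ define
$$z^*_k(\xi)=\sum_{a:\,k_a=k}\chi_a\zeta^{t_a\xi}\,\widehat z_a(\xi),\qquad
b^*_k(\xi)=\sum_{a:\,k_a=k}\chi_a\zeta^{t_a\xi}\,\widehat b_a(\xi).$$
For $\xi\in\mathcal B_D$, replace the inner sum in \eqref{eq:fourier} by $\sum_kz^*_k(\xi)\overline{b^*_k(\xi)}$.

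\emph{The error.} Pairs of equal colors contribute exactly as before. The error from this band at entry $s$ is therefore
$$\sum_{a\ne a'}\ind{k_a=k_{a'}}\,\chi_a\overline{\chi_{a'}}\cdot\frac1G\sum_{\xi\in\mathcal B_D}\zeta^{(t_a-t_{a'}-s)\xi}\,\widehat z_a(\xi)\overline{\widehat b_{a'}(\xi)} .$$
As $\mathbb E\chi_a=\mathbb E\chi_a^2=0$, the variables $\chi_a\overline{\chi_{a'}}$ for ordered pairs $a\ne a'$ have mean zero and are orthonormal. The difference $t_a-t_{a'}$ is uniform, so distinct frequencies are orthogonal as well. Hence the error has mean zero, and its expected squared magnitude is
$$\frac1{KG^2}\sum_{a\ne a'}\sum_{\xi\in\mathcal B_D}|\widehat z_a(\xi)|^2|\widehat b_{a'}(\xi)|^2
\le\frac1{KG^2}\sum_{\xi\in\mathcal B_D}E_z(\xi)E_b(\xi)\le\frac{h^2}{KD}.$$
We use independent choices for the $1+\log_2G$ bands, so the total variance is at most $\Delta^2/10$. By Chebyshev's inequality a given entry is within $\Delta$ with probability at least $9/10$. Repeat $\bigo(\log n)$ times and take medians of the real parts.

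\emph{The time.} The values $\sum_kz^*_k(\xi)\overline{b^*_k(\xi)}$ on a band are the product of a sparse vector with the matrix
$$B_{(k,i),\xi}=\zeta^{i\xi}\,\overline{b^*_k(\xi)},\qquad (k,i)\in[K]\times\Z_G,\quad\xi\in\mathcal B_D .$$
The vector is formed by adding $\chi_az_a(i)$ to coordinate $(k_a,i+t_a)$ for every position $i$ of the text list, where $a$ is the color of $i$. It has at most $m$ nonzero entries. The matrix does not depend on the text list, and it is built in time $\tO(\poly(m))$.

Write $y=(1+\sqrt c)^2$ and $v=\max(1,\,y-\log_mD)$. The matrix has $M=KG=\tO(m^v)$ rows and at most $D\le M$ columns. Apply Theorem~\ref{th:sparse} with $Q=m$ and $x=1-1/v$. Then $M^{1-x}=\tO(m)$, so the cost is $D^x$. If $v=1$, this equals $1$. Otherwise
$$\log_mD^x=(y-v)(1-1/v)=y+1-v-y/v\le y+1-2\sqrt y=c .$$
Finally, one FFT per text list and repetition evaluates \eqref{eq:fourier}.
\end{proof}

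\subsection{Marking}\label{sec:marking}
To turn additive error into relative error, we must make the lists small when the distance is small. This subsection adapts \cite[Section 2]{Uzn26}. Fix a number $H$, a nonempty set $\mathcal C$ of alignments with $S[t]\le H$ for all $t\in\mathcal C$, and a length $m'\le\lceil m/2\rceil$. We consider only the contribution of the first $m'$ letters of the pattern.

\paragraph{Blocks.}
Let $L=\lceil\log_{1.1}m\rceil$, $\rho=\lceil m/(4L)\rceil$ and $m''=m'+\rho-1$. Note that
\begin{equation}\label{eq:room}
m'+L(\rho-1)\le m .
\end{equation}
Cut the range of alignments into intervals of length $\rho$. A \emph{block} is a nonempty intersection of such an interval with $\mathcal C$. There are $\tO(n/m)$ blocks. If $t_0$ is the first alignment of a block, the \emph{text of the block} is $X_i=T_{t_0+i}$ for $i\in[m'']$. At alignment $t_0+s$, the letter $X_{j+s}$ is aligned with $P_j$.

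Let $\Pi\subseteq[\rho]$ consist of all differences $t-t_0$, collected over \emph{all} blocks and all their alignments $t$. In particular $0\in\Pi$. If $s\in\Pi$, then $t_0,t_0+s\in\mathcal C$ for some $t_0$. Comparing both $P_j$ and $P_{j+s}$ with $T_{t_0+s+j}$ and using \eqref{eq:triangle}, we get
\begin{equation}\label{eq:period}
\sum_{j<m-s}d(P_j,P_{j+s})\le2^{p+1}H .
\end{equation}

\paragraph{Reference values.}
Let $R_0=\{0\}$ and $R_{k+1}=R_k+\Pi$. Since $R_L\subseteq[m]$ and $1.1^L\ge m$, some $k<L$ satisfies $|R_{k+1}|\le1.1|R_k|$. Find it with $\bigo(L)$ convolutions and put $R=R_k$. Draw $\Theta(\log n)$ independent uniform samples $o$ from $R$. For a position $i\in[m'']$ and a real interval $I$, let $\nu_i(I)$ be the fraction of samples with $P_{i+o}\in I$. These indices are in range by \eqref{eq:room}.

\begin{lemma}\label{lem:invariant}
With high probability, $|\nu_{j+s}(I)-\nu_j(I)|\le1/5$ for all $j\in[m']$, all $s\in\Pi$ and all intervals $I$.
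\end{lemma}
\begin{proof}
Both $R$ and $R+s$ lie in $R_{k+1}$, so $|(R+s)\setminus R|\le|R|/10$. The expectations of $\nu_{j+s}(I)$ and $\nu_j(I)$ thus differ by at most $1/10$. There are at most $m$ positions, and intervals cut out $\bigo(m^2)$ different sets of letters of $P$. By Hoeffding's inequality and a union bound, with high probability every $\nu_i(I)$ is within $1/20$ of its expectation.
\end{proof}

Assume from now on that this event holds, and fix a radius $\Lambda>0$. Consider a position $i$ holding a letter $x$, either in the pattern prefix or in the text of a block. We call it
\begin{itemize}
\item \emph{marked} if $\nu_i([x-\Lambda,x+\Lambda])<3/4$,
\item \emph{close} if $\nu_i([x-2\Lambda,x+2\Lambda])>1/2$.
\end{itemize}
Both conditions can be tested in time $\tO(1)$. For positions of the pattern they do not depend on the block.

\begin{lemma}\label{lem:marks}
The pattern prefix, and the text of each block, have at most $h=4(2L)^{p+1}H/\Lambda^p$ marked positions each.
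\end{lemma}
\begin{proof}
Write a sample as $o=s_1+\cdots+s_k$ with $s_l\in\Pi$ and $k<L$. Apply \eqref{eq:triangle} to the chain $X_i,P_i,P_{i+s_1},\ldots,P_{i+o}$ and sum over $i\in[m'']$. By $S[t_0]\le H$ and \eqref{eq:period},
$$\sum_id(X_i,P_{i+o})\le L^p\big(H+k\,2^{p+1}H\big)\le(2L)^{p+1}H .$$
The same bound holds with $P_i$ in place of $X_i$. Now average over the samples. A marked position contributes at least $\Lambda^p/4$ to the average.
\end{proof}

\begin{lemma}\label{lem:close}
Let $j\in[m']$ and $s\in\Pi$. Suppose that one of the aligned letters $X_{j+s}$ and $P_j$ is at an unmarked position. Call this letter $x$ and the other one $y$. If $|x-y|\le\Lambda$, then the position of $y$ is close. If the position of $y$ is close, then $|x-y|\le3\Lambda$.
\end{lemma}
\begin{proof}
Let $i$ be the position of $y$. By Lemma~\ref{lem:invariant}, $\nu_i([x-\Lambda,x+\Lambda])\ge3/4-1/5>1/2$. If $|x-y|\le\Lambda$, this interval lies inside $[y-2\Lambda,y+2\Lambda]$, so $i$ is close. If $i$ is close, both intervals have $\nu_i$-measure above $1/2$, so they intersect.
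\end{proof}

\paragraph{Splitting a term.}
Fix a term \eqref{eq:term} and an integer $\sigma\ge1$. Give a text letter $x$ the color $\lfloor x/r\rfloor$ and the weight $f(x)$. Give a pattern letter $y$ the color $\lfloor y/r\rfloor+e$ and the weight $g(y)$. The contribution of the term at alignment $t_0+s$ is then $A\cdot\mathrm{Cor}[s]$. Take $\Lambda=4\sigma r$, and form three correlations by restricting the two lists as follows.
\begin{center}
\begin{tabular}{llll}
 & text positions & pattern positions & colors\\\hline
$\mathrm{Cor}_1$ & unmarked & close & reduced modulo $17\sigma$\\
$\mathrm{Cor}_2$ & marked and close & unmarked & reduced modulo $17\sigma$\\
$\mathrm{Cor}_3$ & marked & marked & unchanged
\end{tabular}
\end{center}

\begin{lemma}\label{lem:split}
For all $s\in\Pi$ we have $\mathrm{Cor}[s]=\mathrm{Cor}_1[s]+\mathrm{Cor}_2[s]+\mathrm{Cor}_3[s]$.
\end{lemma}
\begin{proof}
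Aligned letters of equal color satisfy $|x-y|\le4r\le\Lambda$. By the first claim of Lemma~\ref{lem:close}, such a pair belongs to exactly one row of the table. By the second claim, \emph{every} aligned pair in the first two rows satisfies $|x-y|\le12\sigma r$. Its colors then differ by at most $12\sigma+4<17\sigma$, so the reduction modulo $17\sigma$ creates no new equalities.
\end{proof}

\subsection{Algorithm for \texorpdfstring{$p\ge0$}{p >= 0}}
An array $S'$ with $S[t]\le S'[t]\le2S[t]$ for all $t$ can be computed with high probability in time $\tO(n)$. This follows from \cite{Kar93} for $p=0$, and from \cite[Theorems 1.1 and 1.2]{SU19}, run with constant accuracy, for $p>0$.

\begin{algo}\label{algo}
\ \\ \textbf{Input:} the text $T$, the pattern $P$, the accuracy $\eps$ and an integer $\sigma\ge1$.
\\ \textbf{Steps:}
\begin{enumerate}
\item Compute $S'$, and output $0$ wherever $S'[t]=0$. For each power of two $H$, let $\mathcal C_H=\{t:H/2<S'[t]\le H\}$.
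\item For each nonempty $\mathcal C_H$, build the blocks and the samples of Section~\ref{sec:marking}, with $m'=\lceil m/2\rceil$.
\item For each term \eqref{eq:term} and all blocks of $\mathcal C_H$, compute $\mathrm{Cor}_1$ and $\mathrm{Cor}_2$ exactly, and estimate $\mathrm{Cor}_3$ with additive error $\Delta=\eps H/(8\tau A_0r^p)$.
\item Handle the last $\lfloor m/2\rfloor$ letters of the pattern by repeating steps 2 and 3 on the reversed strings, with $m'=\lfloor m/2\rfloor$.
\item For each $t\in\mathcal C_H$, output the sum of the contributions of all terms in both halves.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Correctness.} Let $t\in\mathcal C_H$, so that $H/4<S[t]\le H$. Replacing $d$ by $\widetilde d$ changes $S[t]$ by at most $\eps S[t]$. By Lemma~\ref{lem:split}, the only other error comes from the $2\tau$ estimates of $\mathrm{Cor}_3$, and it is at most $\eps H/4<\eps S[t]$. The output is thus within a factor $1\pm2\eps$ of $S[t]$. By a union bound, this holds for all $t$ with high probability.

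\emph{Running time.} Everything except the correlations takes time $\tO(n)$. There are $\tO(1)$ pattern lists: three for each choice of $H$, half and term. Each is correlated with $\tO(n/m)$ text lists. In $\mathrm{Cor}_1$ and $\mathrm{Cor}_2$ there are at most $17\sigma$ colors. In $\mathrm{Cor}_3$, Lemma~\ref{lem:marks} gives lists of size at most $h$, where
\begin{equation}\label{eq:ratio}
h^2/\Delta^2=\tO\big(\eps^{-2}\sigma^{-2p}\big).
\end{equation}

If $m\ge\eps^{-2}$, take $\sigma=1$. Use one convolution per color for $\mathrm{Cor}_1$ and $\mathrm{Cor}_2$, and Theorem~\ref{th:uznanski} for $\mathrm{Cor}_3$. The total time is $\tO(n)$.

Now let $m<\eps^{-2}$, and consider the increasing function
$$\varphi(c)=c+2\sqrt c+\frac{2pc}{1-c}.$$
By \eqref{eq:gamma}, $2c/\varphi(c)\le\gamma_p$ on $(0,\theta]$. Let $c$ be the largest number in $(0,\theta]$ with $m^{\varphi(c)}\le\eps^{-2}$. We claim that all correlations can be handled at cost $m^c$.

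If $c=\theta$, take $\sigma=1$ and compute them all exactly by the second part of Lemma~\ref{lem:few}. If $c<\theta$, then $m^{\varphi(c)}=\eps^{-2}$, and we take $\sigma=\lceil m^{c/(1-c)}\rceil$. The first part of Lemma~\ref{lem:few} handles $\mathrm{Cor}_1$ and $\mathrm{Cor}_2$. By \eqref{eq:ratio} we have $h^2/\Delta^2=\tO(m^{c+2\sqrt c})$, so Lemma~\ref{lem:estimate} handles $\mathrm{Cor}_3$. This proves the claim.

The total time is therefore $\tO(nm^{c+\delta}+m^C)$. Finally,
$$m^c\le\eps^{-2c/\varphi(c)}\le\eps^{-\gamma_p},\qquad m^\delta\le\eps^{-2\delta},\qquad m^C\le\eps^{-2C},$$
and the theorem follows after renaming $\delta$ and $C$.
\end{proof}

\section{Hamming distances}\label{sec:hamming}
For $p=0$ the parameter $\sigma$ does not affect \eqref{eq:ratio}, so we may take $\sigma=1$. Then $\mathrm{Cor}_1$ and $\mathrm{Cor}_2$ need only $\bigo(1)$ convolutions. The maximum in \eqref{eq:gamma} is attained at $c=\theta$, which gives $\gamma_0=2/(2+\sqrt5)=2\sqrt5-4$. The slowest case is $m=\eps^{-(\sqrt5-1)}$, where estimating $\mathrm{Cor}_3$ becomes as expensive as computing it exactly.

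We close by explaining the barrier at $1/2$. With $\eps=1/(3m)$, rounding the estimates gives the exact Hamming distances. So a running time $\tO(n/\eps^\gamma+\poly(1/\eps))$ with $\gamma<1/2$ solves the exact problem polynomially faster than $n\sqrt m$ when $m=n^\alpha$ for a small constant $\alpha>0$. Gawrychowski and Uzna\'nski \cite{GU18} showed that a combinatorial algorithm doing this would refute the combinatorial Boolean matrix multiplication conjecture. Our algorithm calls no matrix multiplication routine, but it is algebraic. Indeed, the case $x=0$ of Theorem~\ref{th:sparse} multiplies a very long matrix by a square one in almost linear time, as first achieved by Lotti and Romani \cite{LR83}. We do not know whether the exponents $\gamma_p$ are optimal.

\end{document}
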